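\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand\Alg{\mbox{\sc Alg}}
\newcommand\Opt{\mbox{\sc Opt}}
\newcommand\WFA{\mathrm{WFA}}
\newcommand\RR{\mathbb{R}}
\newcommand\MM{\mathbb{M}}
\newcommand\XX{\mathbb{X}}
\newcommand\Oo{\mathcal{O}}
\newcommand\Zz{\mathcal{Z}}
\newcommand\tW{\widetilde{W}}
\newcommand\tow{\operatorname{tow}}
\newcommand\mov{\operatorname{mov}}
\newcommand\diam{\operatorname{diam}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{The competitive ratio of the generalized $k$-server problem\\ is a tower of height $k\pm O(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the generalized $k$-server problem, each of $k$ servers has a metric space of its own. A request names one point in every space, and at least one server must go to its point. Competitive algorithms for general metric spaces were known only for $k\le 2$. For three or more servers the question was open even on the line.

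We prove that the generalized work function algorithm $\WFA_\lambda$ is competitive for every $k$, on all metric spaces and for every $\lambda\in(0,1)$. For $\lambda=1/2$ its ratio is at most a tower of twos of height $k+4$. We also prove that a tower is necessary. Already for the weighted $k$-server problem on the line, no deterministic algorithm achieves a tower of height $k-2$, and randomization saves at most one more level, up to a constant factor. The best earlier lower bound was doubly exponential.
\end{abstract}

\section{Introduction}

The work function algorithm can be written down for almost any online problem in which one pays for changing state. It is optimal for the $k$-server problem~\cite{KP95,CKZ26}. For several closely related problems it is not competitive at all, unless the movement term in its definition is discounted by a factor $\lambda<1$. The discounted version is the \emph{generalized} work function algorithm, $\WFA_\lambda$. Sitters~\cite{Sit14} proved that it is competitive for the generalized 2-server problem, and asked whether any algorithm has a ratio depending only on $k$ for the generalized, or the weighted, $k$-server problem. We answer this question and determine the order of growth of the ratio.

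An online algorithm $\Alg$ is called \emph{$c$-competitive} if $\Alg(\rho)\le c\cdot\Opt(\rho)+b$ for all request sequences $\rho$, where $\Opt$ is the optimal offline cost and $b$ does not depend on $\rho$. For a randomized algorithm, $\Alg(\rho)$ is the expected cost on the fixed sequence $\rho$; that is, the adversary is oblivious.

The \emph{generalized $k$-server problem}~\cite{KT04} is specified by metric spaces $(\XX_1,d_1),\dots,(\XX_k,d_k)$, with one server and one starting point in each. A request is a tuple $(x_1,\dots,x_k)$ with $x_l\in\XX_l$. It is served when server $l$ stands on $x_l$ for some $l$. The cost is the total distance traveled. The case $\XX_1=\XX_2=\RR$ is the \textsc{cnn} problem. In the \emph{weighted $k$-server problem} all servers share one space, a request is a single point, and each server pays its own weight per unit of distance. This is the special case in which the spaces $\XX_l$ are scaled copies of one space and each request consists of the $k$ copies of one point.

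Let $\tow(0)=1$ and $\tow(i+1)=2^{\tow(i)}$. We show the following.
\begin{itemize}
\item[$\diamond$] For every $k$ and every $\lambda\in(0,1)$, the ratio of $\WFA_\lambda$ is bounded by a function of $k$ and $\lambda$ alone. For $\lambda=1/2$ the bound is $\tow(k+4)$ (Theorem~\ref{th:upper}).
\item[$\diamond$] For the weighted $k$-server problem on the line, the ratio is at least $\tow(k-2)$ for deterministic algorithms and $\Omega(\tow(k-3))$ for randomized algorithms (Theorem~\ref{th:lower}).
\end{itemize}
Hence the best ratio is $\tow(k\pm O(1))$, for the weighted and for the generalized problem, on the line and on general metric spaces, with and without randomization. The range of $\lambda$ cannot be extended to $\lambda=1$, because $\WFA_1$ fails already for the \textsc{cnn} problem~\cite{Sit14}.

\subsection{Known competitive ratios}

Koutsoupias and Taylor~\cite{KT04} proved a lower bound of $6+\sqrt{17}$ for the \textsc{cnn} problem. The first competitive algorithm for two servers is due to Sitters, Stougie and de Paepe~\cite{SSP03,SS06}, and the result for $\WFA_\lambda$ followed in~\cite{Sit14}. For $k\ge3$ no competitive algorithm was known on general metric spaces or on lines; see~\cite{BEK17,BEKN18} and, for a recent account, \cite{Hwa26}. The best lower bound was $\Omega(2^{2^{k-4}})$, proved by Bansal, Eli\'a\v{s} and Koumoutsos~\cite{BEK17} for deterministic algorithms for the weighted problem. Our bounds are not tuned for small $k$, and for $k=2$ they do not improve the known constants.

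\subsection{Special cases and variants}

Much more is known when all spaces are uniform. With unit distances, the deterministic ratio lies between $2^k-1$ and $O(k2^k)$~\cite{KT04,BEKN18}. With a different distance in each space it is doubly exponential~\cite{FR94,BEK17,BEKN18}, and $\WFA_\lambda$ has a doubly exponential ratio for the weighted problem on a uniform space~\cite{BEK17}. The randomized ratios in these two settings are $\Theta(k\log k)$ and $\exp(\Theta(k))$, by work of Hwang~\cite{Hwa26} that builds on~\cite{AC21,BMC25}. Theorem~\ref{th:lower} shows that none of these bounds extends to the line.

In the \emph{$w$-point request problem}, a single server must move into a given set of at most $w$ points. Burley~\cite{Bur96} showed that $\WFA_\lambda$ is $O(w2^w)$-competitive for a suitable $\lambda$, and Coester and Tudose~\cite{CT26} recently obtained the optimal order $O(2^w)$ with another algorithm. Our lower bound embeds this problem in the weighted $k$-server problem, with $w$ a tower in $k$.

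\subsection{Metrical service systems}

A \emph{metrical service system}~\cite{CL92,MMS90} consists of a metric space $(\MM,d)$, an origin $\Oo\in\MM$ and a family of nonempty subsets of $\MM$, called requests. A path \emph{serves} a sequence of requests if it visits them in order. The generalized $k$-server problem is the system with $\MM=\XX_1\times\dots\times\XX_k$ and $d=d_1+\dots+d_k$, in which a tuple $x$ stands for the set of all points that agree with $x$ in some coordinate.

\subsection{The work function algorithm: $\WFA_\lambda$}

Fix a request sequence $\rho=r_1\cdots r_n$.

\begin{definition}
The work function value $W_t(s)$ is the minimum length of a path from $\Oo$ to $s$ that serves $r_1\cdots r_t$. The algorithm $\WFA_\lambda$ starts in $z_0=\Oo$ and answers $r_t$ by moving to any point $z_t$ that minimizes $W_t(z)+\lambda d(z_{t-1},z)$ over $z\in\MM$.
\end{definition}

We have $W_0(s)=d(\Oo,s)$ and $W_t\ge W_{t-1}$, with equality on $r_t$. A point $x$ \emph{dominates} $s$ at time $t$ if $W_t(s)=W_t(x)+d(x,s)$. For $t\ge1$, every point is dominated by a point of $r_t$. Throughout, $0<\lambda<1$. Then $z_t$ is not dominated by any other point, and so $z_t\in r_t$.

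\subsection{Paper outline and proof sketch}

Section~\ref{sec:prelim} recalls the extended cost and defines \emph{ladders}. Section~\ref{sec:upper} proves the upper bound, Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:notes} lists open problems. As in~\cite{Sit14}, each lemma is followed by a note on where it is used.

The upper bound follows a scheme from~\cite{Bur96,SS06,Sit14}. The potential is an optimum over short lists of points with rapidly decreasing weights. The points of an optimal list lie on the last request. One place in the list turns out to be unused, and filling it with the point of largest slack pays for the request. In~\cite{Sit14}, a new point of the list is measured against a box or a product of spheres spanned by the earlier points. These sets are made for $k=2$.

We use no such sets. Instead, each point of the list comes with a stretch of the \emph{future} request sequence that is expensive to serve from this point and cheap to serve from all earlier points. (Potentials that optimize over future requests go back to Chrobak and Larmore~\cite{CL92}.) An optimal list then forms a ladder, and the list has an unused place as soon as all ladders are short. This gives a criterion for competitiveness that holds for every finite metrical service system (Theorem~\ref{th:criterion}) and leaves a purely offline question.

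To bound the length of a ladder, we extract from it a sunflower in the sense of Erd\H{o}s and Rado~\cite{ER60}: many points that nearly agree in a set $A$ of coordinates and are spread out in the others. We obtain many short paths, and each request is served in the coordinates of $A$ by almost all of them. These paths must be combined into one short path that serves \emph{every} request. The difficulty is that they can split and merge at arbitrarily small scales. We capture this by a finite game, whose analysis costs one exponential per server. The statement we prove plays the role that the dichotomy theorems of~\cite{BEK17} play for uniform spaces.

The lower bound shows that this loss is real. It is known from~\cite{FR94,BEK17} that light servers can be used to force a heavy server into a prescribed set. In the construction of~\cite{BEK17}, on a uniform space, each light server roughly squares the size of the set. We show that on the line each light server exponentiates it.

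\section{Preliminaries}\label{sec:prelim}

In this section and in Sections~\ref{sec:potential} and~\ref{sec:properties}, $\MM$ is the space of an arbitrary \emph{finite} metrical service system. Finiteness only serves to make all minima and maxima exist, and it is removed in Section~\ref{sec:applied}.

\subsection{The extended cost}

Let
\[
\tW_t(s)=\min_{x\in\MM}\{W_t(x)+\lambda d(s,x)\}.
\]
This function is $\lambda$-Lipschitz. For $t\ge1$ the minimum is attained in $r_t$, so $\tW_t(s)-W_{t-1}(s)$ is the slack of $s$ with respect to $r_t$ in the terminology of~\cite{Bur96,Sit14}.

\begin{definition}
The extended cost of request $r_t$ is $\nabla_t=\max_{s\in\MM}\{\tW_t(s)-W_{t-1}(s)\}$.
\end{definition}

Taking for $s$ a minimizer of $W_{t-1}$ shows that $\nabla_t\ge0$. The next lemma is standard~\cite{CL92,Bur96,Sit14}.

\begin{lemma}\label{lem:extended}
$\lambda\cdot\WFA_\lambda(\rho)\le\sum_{t=1}^n\nabla_t$. (Used in proof of Theorem~\ref{th:criterion}.)
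\end{lemma}
\begin{proof}
We have $W_t(z_t)+\lambda d(z_{t-1},z_t)=\tW_t(z_{t-1})\le W_{t-1}(z_{t-1})+\nabla_t$. Sum over $t$, and use $W_0(z_0)=0$ and $W_n(z_n)\ge0$.
\end{proof}

\subsection{Ladders}

For a request sequence $\tau$, let $V_\tau(s)$ be the minimum length of a path that starts in $s$, serves $\tau$ and ends anywhere. This function is $1$-Lipschitz. For $t\le u\le n$ we write $V_{t,u}$ for $V_\tau$ with $\tau=r_{t+1}\cdots r_u$; in particular $V_{t,t}=0$. For $1\le t\le u$ and $s\in r_t$ we have
\begin{equation}\label{eq:same}
W_{t-1}(s)=W_t(s)\qquad\text{and}\qquad V_{t-1,u}(s)=V_{t,u}(s).
\end{equation}

\begin{lemma}\label{lem:rise}
For all $s\in\MM$ and $0\le t\le u\le n$,
\begin{enumerate}
\item[(a)] $\tW_u(s)-W_t(s)\le 2V_{t,u}(s)$, and
\item[(b)] $\tW_u(s)-W_0(s)\le 2\,\Opt(\rho)$.
\end{enumerate}
(Used in proof of Lemma~\ref{lem:short} and Theorem~\ref{th:criterion}.)
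\end{lemma}
\begin{proof}
(a) Let $q$ be the endpoint of a path that attains $V_{t,u}(s)$. Then $W_u(q)\le W_t(s)+V_{t,u}(s)$ and $d(s,q)\le V_{t,u}(s)$.

(b) Let $q$ be the endpoint of an optimal solution for $\rho$. Then $W_u(q)\le\Opt(\rho)$ and $d(s,q)\le W_0(s)+\Opt(\rho)$.

In both cases the claim follows from $\tW_u(s)\le W_u(q)+d(s,q)$.
\end{proof}

\begin{definition}
Let $L\ge1$. An \emph{$L$-ladder of length $m$} consists of points $s_1,\dots,s_m$, request sequences $\tau_1,\dots,\tau_m$ and numbers $\varepsilon_1\ge\dots\ge\varepsilon_m>0$ such that, for every $j$,
\[
V_{\tau_j}(s_j)\ge L\varepsilon_j\qquad\text{and}\qquad V_{\tau_j}(s_i)\le\varepsilon_j\ \text{ for all } i<j .
\]
\end{definition}

A ladder is a metric version of the triangular pattern of configurations and requests that is bounded by the polynomial method in~\cite{BEKN18}. The main difference is that $\tau_j$ is a sequence of any length rather than one request.

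\section{The generalized $k$-server problem}\label{sec:upper}

\begin{theorem}\label{th:upper}
Let $k\ge2$ and $0<\lambda<1$. For the generalized $k$-server problem on arbitrary metric spaces, and for every request sequence $\rho$,
\[
\WFA_\lambda(\rho)\le\left(\frac1{\lambda(1-\lambda)}\right)^{\tow(k+3)/2}\Opt(\rho).
\]
In particular, $\WFA_{1/2}$ is $\tow(k+4)$-competitive.
\end{theorem}

We derive this from the following criterion, which is proved in the next two subsections.

\begin{theorem}\label{th:criterion}
If a finite metrical service system has no $L$-ladder of length $N$, then for every $\lambda\in(0,1)$ and every request sequence $\rho$,
\[
\WFA_\lambda(\rho)\le\frac1\lambda\left(\frac{6NL}{1-\lambda}\right)^{N}\Opt(\rho).
\]
\end{theorem}

\subsection{The potential function}\label{sec:potential}

Let $N$ and $L$ be as in Theorem~\ref{th:criterion}, and put $\beta=6NL/(1-\lambda)$. A \emph{list at time $t$} is a sequence of pairs $(s_1,u_1),\dots,(s_m,u_m)$ with $0\le m\le N$, $s_j\in\MM$ and $u_j\in\{t,\dots,n\}$. The $u_j$ need not be ordered. The \emph{penalty} and the \emph{gain} of entry $j$ are
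\[
p_j=\max_{i<j}V_{t,u_j}(s_i)\qquad\text{and}\qquad g_j=\tW_{u_j}(s_j)-W_t(s_j)-4jL\,p_j ,
\]
where $p_1=0$. The \emph{value} of the list is $\sum_{j=1}^m\beta^{-j}g_j$. The potential $\Phi_t$ is the largest value of a list at time $t$. The empty list shows that $\Phi_t\ge0$. The potential depends on future requests, which is harmless since it appears only in the analysis.

\subsection{Properties of the potential function}\label{sec:properties}

Fix $t\ge1$. Among the lists at time $t$ with value $\Phi_t$, fix a shortest one, $(s_1,u_1),\dots,(s_m,u_m)$.

\begin{lemma}\label{lem:onrequest}
For every $j$ we have $g_j>0$ and $s_j\in r_t$. (Used in proof of Lemmas~\ref{lem:short} and~\ref{lem:decrease}.)
\end{lemma}
\begin{proof}
Suppose that some gain is not positive, and delete the last entry with this property. Each later entry moves one place forward. Its gain was positive and does not decrease, and its weight increases. So we get a shorter list of at least the same value, a contradiction.

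Now suppose that $s_j\notin r_t$. Replace $s_j$ by a point of $r_t$ that dominates it, at distance $\delta>0$. The term $W_t(s_j)$ drops by $\delta$ and $\tW_{u_j}(s_j)$ drops by at most $\lambda\delta$, so $g_j$ grows by at least $(1-\lambda)\delta$. Earlier gains are unchanged. Each later penalty grows by at most $\delta$, so each later gain drops by at most $4NL\delta$. The value therefore grows by at least
\[
\beta^{-j}\delta\left(1-\lambda-\frac{4NL}{\beta-1}\right)>0,
\]
which is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:short}
$m<N$. (Follows from Lemmas~\ref{lem:rise} and~\ref{lem:onrequest}. Used in proof of Lemma~\ref{lem:decrease}.)
\end{lemma}
\begin{proof}
We show that the list gives an $L$-ladder of length $m$. Let $\delta_j=V_{t,u_j}(s_j)$. By Lemmas~\ref{lem:rise}(a) and~\ref{lem:onrequest},
\begin{equation}\label{eq:gain}
0<g_j\le2\delta_j-4Lp_j .
\end{equation}
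Fix $i$ and let $G=\max_{j\ge i}g_j$. For $j>i$, consider the list formed by the first $i-1$ entries followed by $(s_j,u_j)$. Its last entry has penalty at most $p_j$, and hence gain at least $g_j+4(j-i)Lp_j$. The value of this list is at most $\Phi_t$. Since $\sum_{h>i}\beta^{-h}\le\beta^{-i}/2$, we obtain
\begin{equation}\label{eq:exchange}
g_j+4Lp_j\le g_i+G/2\qquad\text{for all } j>i .
\end{equation}
It follows that $G\le g_i+G/2$, that is, $G\le2g_i$. Now \eqref{eq:exchange} and~\eqref{eq:gain} give $4Lp_j\le2g_i\le4\delta_i$ for $j>i$. Also $Lp_j\le\delta_j$ by~\eqref{eq:gain}. Thus $Lp_j\le\delta_i$ whenever $i\le j$.

So the points $s_j$, the sequences $\tau_j=r_{t+1}\cdots r_{u_j}$ and the numbers $\varepsilon_j=\frac1L\min_{i\le j}\delta_i$ form an $L$-ladder.
\end{proof}

\begin{lemma}\label{lem:decrease}
$\Phi_{t-1}-\Phi_t\ge\beta^{-N}\nabla_t$. (Follows from Lemmas~\ref{lem:onrequest} and~\ref{lem:short}. Used in proof of Theorem~\ref{th:criterion}.)
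\end{lemma}
\begin{proof}
Read the same pairs as a list at time $t-1$. All $s_j$ lie in $r_t$, so by~\eqref{eq:same} no penalty or gain changes. As $m<N$, we may append the entry $(\xi,t)$, where $\xi$ attains the maximum in the definition of $\nabla_t$. Its penalty is $0$, because $V_{t-1,t}(s_i)=0$ for all $i\le m$. Its gain is therefore $\tW_t(\xi)-W_{t-1}(\xi)=\nabla_t\ge0$, and its weight is at least $\beta^{-N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
By Lemma~\ref{lem:rise}(b), every gain at time $0$ is at most $2\,\Opt(\rho)$. Hence $\Phi_0\le2\,\Opt(\rho)/(\beta-1)\le\Opt(\rho)$. Summing Lemma~\ref{lem:decrease} over $t$ gives $\sum_t\nabla_t\le\beta^N(\Phi_0-\Phi_n)\le\beta^N\Opt(\rho)$. Now apply Lemma~\ref{lem:extended}.
\end{proof}

\subsection{A splitting game}\label{sec:game}

It remains to show that ladders in the generalized $k$-server problem are short. We start with the combinatorial part of the argument.

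The game is given by a finite nonempty set $E$, a finite set $A$ of \emph{colors} and a nonempty family $\Zz$ of subsets of $E$. For each color $l$ there is a \emph{kept set} $C_l$, initially equal to $E$. In a move, Splitter picks a color $l$ and divides $C_l$ into two nonempty parts. Chooser keeps one part as the new $C_l$. The other part is discarded and becomes a \emph{piece} of color $l$. At any time, $C_l$ and the pieces of color $l$ partition $E$. We call them the \emph{classes} of color $l$.

For $B\subseteq A$, a \emph{$B$-union} is a set $Z\cup\bigcup_{l\in B}D_l$, where $Z\in\Zz$ and each $D_l$ is empty or a piece of color $l$. A position is \emph{lost} if $E$ is an $A$-union. It is \emph{winning} if Chooser has a strategy under which neither this position nor any later one is lost.

Define an increasing sequence by $K_0=2$ and, for $a\ge1$,
\begin{equation}\label{eq:K}
R_a=2a^2\,2^aK_{a-1},\qquad K_a=2\cdot4^{R_a^{\,a}}K_{a-1}.
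\end{equation}

\begin{lemma}\label{lem:game}
Let $a=|A|$. If there is a probability measure $\mu$ on $E$ with $\mu(Z)\le1/K_a$ for all $Z\in\Zz$, then the initial position is winning. (Used in proof of Lemma~\ref{lem:ladder}.)
\end{lemma}
\begin{proof}
We use induction on $a$. For $a=0$ there are no moves and $E\notin\Zz$. Let $a\ge1$ and write $R=R_a$.

\smallskip\noindent\emph{Exits.} An \emph{exit} from a position consists of a proper subset $B\subsetneq A$, a set $F\subseteq E$ and a probability measure on $F$ such that
\begin{enumerate}
\item[(i)] $F\subseteq C_l$ for $l\in B$, and $F\cap C_l=\emptyset$ for $l\in A\setminus B$;
\item[(ii)] every $(A\setminus B)$-union meets $F$ in a set of measure at most $1/K_{a-1}$.
\end{enumerate}
A position with an exit is winning. To see this, consider the smaller game on $F$ with color set $B$, whose family consists of the intersections of $F$ with the present $(A\setminus B)$-unions. By (ii) and induction, Chooser has a winning strategy for it. She follows this strategy whenever Splitter properly divides $C_l\cap F$ for some $l\in B$. For other moves in a color $l\in B$ she keeps the part that contains $C_l\cap F$, and in the remaining colors she plays arbitrarily. By (i), the earlier pieces with a color in $B$ and the later pieces with a color outside $B$ are disjoint from $F$. So a lost position of the original game would give a lost position of the smaller game.

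\smallskip\noindent\emph{The strategy.} Let $H=\bigcap_{l\in A}C_l$. Until an exit exists, Chooser keeps the part that leaves $\mu(H)$ largest. A move then reduces $\mu(H)$ by a factor of at most $2$. Divide the moves into \emph{epochs}: an epoch ends with the first move after which $\mu(H)$ is at most half of what it was at the start of the epoch. An epoch reduces $\mu(H)$ by a factor of at most $4$. So up to the end of epoch $R^a$ we have $\mu(H)\ge4^{-R^a}>1/K_a$. Since $H$ is disjoint from all pieces, no position up to that moment is lost.

It suffices to show that if this strategy is followed for $R^a$ complete epochs, then there is an exit at the end of one of them.

\smallskip\noindent\emph{Finding an exit.} Let $G_i$ be the set of elements that leave $H$ during epoch $i$. These sets are disjoint, and $\mu(G_i)\ge\frac12\cdot4^{-(i-1)}\ge4^{-R^a}$. Define a measure $\nu$ by
\[
\nu(S)=\sum_{i=1}^{R^a}\frac{\mu(S\cap G_i)}{\mu(G_i)} .
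\]
Each $G_i$ has $\nu$-measure $1$, and $\nu\le4^{R^a}\mu$.

For $q=0,\dots,a$, divide the $R^a$ epochs into \emph{$q$-periods} of $R^q$ consecutive epochs each. The $q$-period \emph{of} an element $e\in G_i$ is the one that contains epoch $i$. Let $B_q(e)$ be the set of colors $l$ such that $e\in C_l$ at the end of the $q$-period of $e$. Then
\[
A\supsetneq B_0(e)\supseteq B_1(e)\supseteq\dots\supseteq B_a(e).
\]
These $a+1$ sets have sizes in $\{0,\dots,a-1\}$, so two consecutive ones are equal. Hence there are $q<a$ and $B\subsetneq A$ such that the elements with $B_q(e)=B_{q+1}(e)=B$ have $\nu$-measure at least $R^a/(a2^a)$. Group these elements by their $(q+1)$-period. There are $R^{a-q-1}$ such periods, so one group $F$ satisfies
\[
\nu(F)\ge\frac{R^{q+1}}{a2^a}\ge1 .
\]

Consider the position at the end of the $(q+1)$-period of this group. Condition (i) holds because $B_{q+1}(e)=B$ for all $e\in F$. Let $l\in A\setminus B$. An element $e\in F$ is in $H\subseteq C_l$ at the start of its $q$-period, and it is not in $C_l$ at the end of it. So $e$ is discarded in color $l$ during its own $q$-period. A piece $D$ of color $l$ is discarded in a single move. All elements of $D\cap F$ therefore have the same $q$-period, and $\nu(D\cap F)\le R^q$. For every $(A\setminus B)$-union $S$ we conclude that
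\[
\frac{\nu(S\cap F)}{\nu(F)}\le\frac{4^{R^a}}{K_a}+a\cdot\frac{a2^a}{R}=\frac1{2K_{a-1}}+\frac1{2K_{a-1}} .
\]
So (ii) holds for the normalized restriction of $\nu$ to $F$.
\end{proof}

\subsection{Combining paths}\label{sec:paths}

We now turn a winning strategy into a short path. Let $A$ be a set of $a\ge1$ servers and let $E$ be a set of $m$ paths in $\prod_{l\in A}\XX_l$. The position of path $e$ at time $t\in\{1,\dots,T\}$ has coordinates $e_l(t)$. At each time $t$ there is a request with coordinates $x_l(t)$. Let $Z_t$ be the set of paths that \emph{miss} it, meaning that $e_l(t)\ne x_l(t)$ for all $l\in A$. The total movement between times $b$ and $b'$ is
\[
\mov[b,b']=\sum_{t=b}^{b'-1}\sum_{e\in E}\sum_{l\in A}d_l\bigl(e_l(t),e_l(t+1)\bigr).
\]

Consider the game on $E$ with color set $A$ and $\Zz=\{Z_1,\dots,Z_T\}$. For a given position we use the following terms.
\begin{itemize}
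\item[$\diamond$] Its \emph{size} is $\sum_{l\in A}(|C_l|-1)$.
\item[$\diamond$] A \emph{candidate} at time $t$ is a point $y$ with $y_l\in\{e_l(t):e\in C_l\}$ for all $l\in A$.
\item[$\diamond$] Its \emph{spread} at time $t$ is $\Delta(t)=\sum_{l\in A}\diam\{e_l(t):e\in C_l\}$.
\item[$\diamond$] It is \emph{separated} on a time interval if, at every time $t$ of the interval and for every $l\in A$, paths $e,e'$ in different classes of color $l$ have $e_l(t)\ne e'_l(t)$.
\end{itemize}
Note that $\Delta(b')\le\Delta(b)+\mov[b,b']$. Moreover, the distance from any candidate at time $t$ to any candidate at time $t+1$ is at most
\begin{equation}\label{eq:jump}
\mov[t,t+1]+\Delta(t+1).
\end{equation}

\begin{lemma}\label{lem:paths}
Let $\Gamma=2am+3$. Suppose that a winning position of size at most $v$ is separated on $[b,b']$. Then there are candidates $y(b),\dots,y(b')$ such that $y(t)$ serves the request of time $t$, and the path through them has length at most
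\[
\Gamma^v\bigl(\mov[b,b']+\Delta(b)\bigr).
\]
(Used in proof of Lemma~\ref{lem:ladder}.)
\end{lemma}
\begin{proof}
First consider a time $t\in[b,b']$ with $\Delta(t)=0$. There is only one candidate, and we claim that it serves the request. If it does not, then no path $e\in C_l$ has $e_l(t)=x_l(t)$, for any $l\in A$. By separation, the paths with $e_l(t)=x_l(t)$ are then contained in a single piece of color $l$, if there are any. These pieces cover $E$ together with $Z_t$. So the position is lost, a contradiction.

We use induction on $v$. If $v=0$, the spread is always $0$ and the lemma follows from the claim and~\eqref{eq:jump}. For $v\ge1$, we cut $[b,b']$ from left to right into \emph{phases}. Suppose that a phase starts at time $t$.

If $\Delta(t)=0$, the phase consists of time $t$ only, and we use the unique candidate.

If $\Delta(t)>0$, choose $l$ such that $\{e_l(t):e\in C_l\}$ has diameter at least $\Delta(t)/a$. Join two paths of $C_l$ if their $l$-th coordinates at time $t$ are at distance less than $\Delta(t)/(am)$. This graph has at most $m$ vertices, so it is not connected. Let Splitter divide $C_l$ into one component and the rest, and let Chooser answer with a winning move. The phase is the longest interval $[t,t']\subseteq[b,b']$ with
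\[
\mov[t,t']<\frac{\Delta(t)}{am}.
\]
The two parts of $C_l$ cannot meet in coordinate $l$ during the phase, so the new position is separated on $[t,t']$. It is winning, its size is at most $v-1$, its spread is not larger, and its candidates are candidates of the given position. By induction, the phase can be served by such candidates at cost at most $\Gamma^{v-1}(\mov[t,t']+\Delta(t))$. The next phase starts again from the \emph{given} position.

Let the phases start at times $b=t_1<\dots<t_h$. For $i<h$, the definition of a phase gives $\Delta(t_i)\le am\cdot\mov[t_i,t_{i+1}]$. For the last phase we use $\Delta(t_h)\le\Delta(b)+\mov[b,b']$. Hence
\[
\sum_{i=1}^h\Delta(t_i)\le(am+1)\mov[b,b']+\Delta(b).
\]
Concatenate the paths of the phases and bound each step between two phases by~\eqref{eq:jump}. The total length is at most
\[
\Gamma^{v-1}\Bigl(\mov[b,b']+2\sum_{i=1}^h\Delta(t_i)\Bigr)\le\Gamma^{v-1}\bigl((2am+3)\mov[b,b']+2\Delta(b)\bigr),
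\]
which proves the lemma.
\end{proof}

\subsection{The potential applied to $k$ servers}\label{sec:applied}

From now on, let $k\ge2$ and
\[
K=K_{k-1},\qquad N=(2kK)^k+1,\qquad L=N^{N^2}.
\]
Note that $N\ge8k\ge16$.

\begin{lemma}\label{lem:ladder}
The generalized $k$-server problem on finite metric spaces has no $L$-ladder of length $N$. (Follows from Lemmas~\ref{lem:game} and~\ref{lem:paths}. Used in proof of Theorem~\ref{th:upper}.)
\end{lemma}
\begin{proof}
Suppose that $(s_j,\tau_j,\varepsilon_j)_{j\le N}$ is such a ladder. We first find an index $j$, a set $J\subseteq\{1,\dots,j-1\}$ and a set $A\subseteq\{1,\dots,k\}$ with these properties:
\begin{enumerate}
\item[(1)] $|J|\ge(2kK)^{k-|A|}$.
\item[(2)] For $l\in A$, the $l$-th coordinates of the points $s_i$, $i\in J\cup\{j\}$, are pairwise at distance at most $2\varepsilon_j$.
\item[(3)] For $l\notin A$, every closed ball of radius $\varepsilon_j$ in $\XX_l$ contains the $l$-th coordinate of $s_i$ for at most $|J|/(kK)$ indices $i\in J$.
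\end{enumerate}
Start with $j=N$, $J=\{1,\dots,N-1\}$ and $A=\emptyset$, so that (1) and (2) hold. If (3) fails for some $l$ and some ball, let $J'\subseteq J$ be the set of indices whose $l$-th coordinate lies in that ball. Add $l$ to $A$, replace $j$ by $\max J'$, and replace $J$ by $J'\setminus\{\max J'\}$. Property (1) is preserved since $|J|/(kK)-1\ge|J|/(2kK)$. Property (2) is preserved since $j$ decreases, so that $\varepsilon_j$ does not decrease. After at most $k$ steps, (3) holds too.

Write $\varepsilon=\varepsilon_j$, and let $T$ be the length of $\tau_j$. We have $T\ge1$ because $V_{\tau_j}(s_j)>0$. For each $i\in J$, take a path of length at most $\varepsilon$ that starts in $s_i$ and serves $\tau_j$. If this path serves a request with a server $l\notin A$, then the $l$-th coordinate of $s_i$ is within distance $\varepsilon$ of that of the request. So by (3), each request is served by a server outside $A$ on at most $|J|/K$ of the paths. In particular, $A\ne\emptyset$.

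Let $E$ consist of the projections of these paths to the coordinates in $A$, one for each $i\in J$, and let $\mu$ be uniform on $E$. In the notation of Section~\ref{sec:paths}, we have $\mu(Z_t)\le1/K\le1/K_{|A|}$ if $|A|<k$, and $\mu(Z_t)=0$ if $|A|=k$. By Lemma~\ref{lem:game}, the initial position of the game is winning. It has one class of each color, so it is separated on $[1,T]$.

Apply Lemma~\ref{lem:paths} to this position. Its size is at most $kN$, and $\Gamma\le N^2$. Further, $\mov[1,T]\le N\varepsilon$. By (2), $\Delta(1)\le4k\varepsilon$, and every candidate at time $1$ is within distance $3k\varepsilon$ of the projection of $s_j$. So we can serve $\tau_j$ from $s_j$, using only the servers in $A$, at a cost of at most
\[
3k\varepsilon+N^{2kN}(N+4k)\varepsilon\le N^{2kN+2}\varepsilon<L\varepsilon .
\]
This contradicts $V_{\tau_j}(s_j)\ge L\varepsilon$.
\end{proof}

\begin{lemma}\label{lem:size}
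$N^4\le\tow(k+3)$. (Used in proof of Theorem~\ref{th:upper}.)
\end{lemma}
\begin{proof}
Let $y_a=\log_2K_a$. By~\eqref{eq:K}, $y_a=y_{a-1}+1+2R_a^{\,a}$. Thus $y_1=18$, and $y_a\ge9(a+1)$ for all $a\ge1$. Let $a\ge2$ and $y=y_{a-1}\ge9a$. Then $R_a\le2^{3a+1+y}\le2^{2y}$, and hence $y_a\le2^{2ay+2}\le2^{y^2/2}$. So $y_a^2\le2^{y_{a-1}^2}$. Since $y_1^2\le\tow(4)$, induction gives $y_a^2\le\tow(a+3)$ for all $a\ge1$.

Finally, $4k\le K$ implies $N\le K^{2k}$. Therefore $N^4\le2^{8ky_{k-1}}\le2^{y_{k-1}^2}\le\tow(k+3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
Fix $\rho$. Let $\XX'_l\subseteq\XX_l$ consist of the starting point of server $l$ and the $l$-th coordinates of the requests in $\rho$, and let $\MM'=\prod_l\XX'_l$. Given any path, assign each request to a server that serves it, and let each server travel directly from one assigned point to the next. This shows that
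\[
W_t(s)=\min_{x\in\MM'}\{W'_t(x)+d(x,s)\},
\]
where $W'_t$ is the work function of the finite instance on $\MM'$. So $W_t=W'_t$ on $\MM'$, and every other point is dominated by a point of $\MM'$. Consequently $\WFA_\lambda$ is well defined and stays in $\MM'$, its moves are moves of $\WFA_\lambda$ on the finite instance, and the two instances have the same optimum.

By Theorem~\ref{th:criterion} and Lemma~\ref{lem:ladder}, the ratio is at most $\lambda^{-1}(1-\lambda)^{-N}(6NL)^N$. Put $\theta=1/(\lambda(1-\lambda))\ge4$. Since $(6NL)^N\le N^{2N^3}\le\theta^{N^3\log_2N}$, the ratio is at most
\[
\theta^{N+N^3\log_2N}\le\theta^{N^4/2}\le\theta^{\tow(k+3)/2},
\]
where we used $N\ge16$ and Lemma~\ref{lem:size}. For $\lambda=1/2$ we have $\theta=4$, and the bound equals $\tow(k+4)$.
\end{proof}

\section{A lower bound on the line}\label{sec:lower}

\begin{theorem}\label{th:lower}
There is a constant $c_0>0$ such that, for every $k\ge3$, the following holds for the weighted $k$-server problem on the real line.
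\begin{enumerate}
\item[(a)] There are weights for which no deterministic algorithm is $\tow(k-2)$-competitive.
\item[(b)] There are weights for which no randomized algorithm is $c_0\tow(k-3)$-competitive.
\end{enumerate}
The same bounds therefore hold for the generalized $k$-server problem with $\XX_1=\dots=\XX_k=\RR$.
\end{theorem}

We interpolate between the weighted $k$-server problem and the $w$-point request problem. In problem $S(j,w)$ there are $j$ weighted servers on the line, all starting in $0$. A request is a nonempty set of at most $w$ points, and it is served when some server stands in it. Thus $S(k,1)$ is the problem of Theorem~\ref{th:lower}. We treat both parts of the theorem together: \emph{algorithm} means deterministic algorithm throughout, or randomized algorithm throughout.

\begin{definition}
Let $c>0$. Problem $S(j,w)$ is \emph{$c$-hard} if there are positive weights, a finite set $\Sigma$ of finite request sequences and an $\varepsilon>0$ such that every online algorithm has $\Alg(\sigma)\ge c\cdot\Opt(\sigma)+\varepsilon$ for some $\sigma\in\Sigma$.
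\end{definition}

Scaling the line turns $\varepsilon$ into any positive number without changing the weights. So for these weights a $c$-hard problem has no $c$-competitive algorithm, whatever the additive constant.

\subsection{One server}

We use two published bounds for the classical $w$-server problem. On every metric space with more than $w$ points, the deterministic competitive ratio is at least $w$ (Manasse, McGeoch and Sleator~\cite{MMS90}). On every such space the randomized ratio is at least $c_0\log_2w$, for an absolute constant $c_0>0$ (Bubeck, Coester and Rabani~\cite{BCR23}).

\begin{lemma}\label{lem:base}
$S(1,w)$ is $c$-hard for deterministic algorithms if $c<w$, and for randomized algorithms if $c<c_0\log_2w$. (Used in proof of Theorem~\ref{th:lower}.)
\end{lemma}
\begin{proof}
Use weight $1$ and only the requests $\{0,\dots,w\}\setminus\{p\}$ with $p\in\{0,\dots,w\}$. This is the $w$-server problem on the $w+1$ points $0,\dots,w$, with our server in the role of the unoccupied point. So no algorithm is $c$-competitive.

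An algorithm assigns to each history a distribution on these $w+1$ points, which is a point mass in the deterministic case. The algorithms thus form a compact space, in which $\Alg(\sigma)\le c\cdot\Opt(\sigma)+1$ is a closed condition for each $\sigma$. No algorithm satisfies all of these conditions. Hence there are finitely many that no algorithm satisfies simultaneously.
\end{proof}

\subsection{Trading a server for larger requests}

Call a pair $(w,w')$ \emph{admissible} if $w'=2w$, or if $w\ge2$ and $w'=2^{w-1}$. A \emph{walk} for a sequence of sets is a sequence of reals, one for each set. It \emph{meets} a set if the corresponding real lies in that set.

\begin{lemma}\label{lem:block}
Let $(w,w')$ be admissible, let $P$ be a set of $w'$ reals, let $J=[a,b]$ with $a<b$ be disjoint from $P$, and let $\Lambda>0$. There is a finite sequence of subsets of $P\cup J$, each of at most $w$ points, such that
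\begin{enumerate}
\item[(a)] for every $p\in P$, some walk in $P\cup J$ of length at most $b-a$ meets all sets that do not contain $p$;
\item[(b)] every walk in $\RR$ that meets all sets has length at least $\Lambda$.
\end{enumerate}
(Used in proof of Lemma~\ref{lem:reduction}.)
\end{lemma}
\begin{proof}
Divide $P$ into two halves $P_0$ and $P_1$. If $w'=2w$, alternate between $P_0$ and $P_1$ often enough for (b) to hold. For (a), stay at one point of the half that does not contain $p$.

For $w'=2^{w-1}$ we use induction on $w$, and we prove (a) with a walk inside $J$. If $w=2$, alternate often enough between the disjoint sets $P_0\cup\{b\}$ and $P_1\cup\{a\}$. For (a), stay at $a$ if $p\in P_0$ and at $b$ if $p\in P_1$.

Let $w>2$. Choose an integer $h\ge1$ with $h(b-a)\ge\Lambda$, and put $\delta=(b-a)/(3h)$. Take the sequence for $w-1$, $P_0$, $[a,a+\delta]$ and $\Lambda$, and add the point $b$ to each of its sets. Call the result $\pi_0$. Likewise, obtain $\pi_1$ from the sequence for $w-1$, $P_1$, $[b-\delta,b]$ and $\Lambda$ by adding the point $a$ to each set. The required sequence is $\pi_0\pi_1$, repeated $h$ times.

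For (a), assume by symmetry that $p\in P_0$. During each copy of $\pi_0$, follow the walk in $[a,a+\delta]$ given by induction. During each copy of $\pi_1$, stay at $a$. One repetition costs at most $3\delta$, so the length is at most $b-a$.

For (b), suppose that the walk avoids $b$ during some copy of $\pi_0$, or avoids $a$ during some copy of $\pi_1$. Then it has length at least $\Lambda$ by induction. Otherwise it travels from $b$ to $a$ in each of the $h$ repetitions.
\end{proof}

\begin{lemma}\label{lem:reduction}
If $(w,w')$ is admissible and $S(j,w')$ is $c$-hard, then $S(j+1,w)$ is $c$-hard. (Follows from Lemma~\ref{lem:block}. Used in proof of Theorem~\ref{th:lower}.)
\end{lemma}
\begin{proof}
Take weights, $\Sigma$ and $\varepsilon$ that show the hardness of $S(j,w')$. We keep these $j$ \emph{heavy} servers and add a \emph{light} one. Let $n\ge1$ bound the lengths of the sequences in $\Sigma$. Let $I$ be a compact interval of length $|I|>0$ that contains $0$ and all points requested in $\Sigma$. Let $B$ be $n|I|$ times the sum of the $j$ weights. An algorithm for $S(j,w')$ that stays in $I$ pays at most $B$ on any $\sigma\in\Sigma$. Call a point \emph{far} if it lies outside $I$ and every heavy server has to pay at least $B$ to reach it from $0$.

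\smallskip\noindent\emph{The instance.} Extend each request $P$ that occurs in $\Sigma$ by far points to a set $P^+$ of exactly $w'$ points. Choose a compact interval $J$ of positive length that consists of far points and is disjoint from all sets $P^+$. Let $I^+$ be a compact interval that contains $0$, $J$ and all sets $P^+$. Give the light server a weight $\omega>0$ with $2cn\omega|I^+|\le\varepsilon/2$. The \emph{block} of $P$ is the sequence of Lemma~\ref{lem:block} for $P^+$, $J$ and $\Lambda=B/\omega$. For $\sigma\in\Sigma$, let $\sigma^+$ be obtained by replacing each request by its block.

\smallskip\noindent\emph{The offline cost.} Let the heavy servers follow an optimal solution for $\sigma$. During the block of $P$, one of them stands on some $p\in P$. The light server goes to the start of the walk of Lemma~\ref{lem:block}(a) and follows it. This gives
\begin{equation}\label{eq:offline}
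\Opt(\sigma^+)\le\Opt(\sigma)+2n\omega|I^+| .
\end{equation}

\smallskip\noindent\emph{The online cost.} Given an algorithm $\Alg^+$ for $S(j+1,w)$, we define an algorithm $\Alg$ for the sequences in $\Sigma$. On request $P$, it feeds the block of $P$ to $\Alg^+$. Suppose that, after some request of the block, a heavy server of $\Alg^+$ stands in $P$. Then $\Alg$ takes the positions of the heavy servers at the first such moment, projects them onto $I$, and moves its servers there. Otherwise the block \emph{fails}, and $\Alg$ moves any server to a point of $P$.

We claim that $\Alg$ pays no more on $\sigma$ than $\Alg^+$ pays on $\sigma^+$, for every outcome of the random choices. If no block fails, this follows from the triangle inequality, since the projection fixes $0$ and does not increase distances. Suppose that the block of $P$ fails. Every point requested in this block is in $P$ or is far. So either a heavy server visits a far point, or the light server serves the whole block. In both cases $\Alg^+$ pays at least $B$, in the second case by Lemma~\ref{lem:block}(b). On the other hand, $\Alg$ stays in $I$ and pays at most $B$. This proves the claim.

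By the claim and~\eqref{eq:offline}, some $\sigma\in\Sigma$ satisfies
\[
\Alg^+(\sigma^+)\ge\Alg(\sigma)\ge c\cdot\Opt(\sigma)+\varepsilon\ge c\cdot\Opt(\sigma^+)+\varepsilon/2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Let $w_0=1$, $w_1=2$, $w_2=4$, and $w_{i+1}=2^{w_i-1}$ for $i\ge2$. Each pair $(w_i,w_{i+1})$ is admissible. By $k-1$ applications of Lemma~\ref{lem:reduction}, $S(k,1)$ is $c$-hard whenever $S(1,w_{k-1})$ is.

We have $w_i\ge2\tow(i-1)$ for all $i\ge1$. This holds for $i=1,2$, and for $i\ge2$ induction gives $w_{i+1}\ge2^{2\tow(i-1)-1}\ge2\tow(i)$. Hence $w_{k-1}>\tow(k-2)$ and $\log_2w_{k-1}>\tow(k-3)$. Both parts now follow from Lemma~\ref{lem:base}.
\end{proof}

\section{Notes and open problems}\label{sec:notes}

The analysis separates the online and the offline difficulty of the problem. Theorem~\ref{th:criterion} uses nothing about the requests, and its bound is only exponential in $N\log(NL)$. The tower comes entirely from the length of ladders, that is, from a question about optimal offline solutions. By Theorems~\ref{th:criterion} and~\ref{th:lower}, no choice of $N$ and $L$ that is elementary in $k$ could make Lemma~\ref{lem:ladder} true.

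\subsection{Open problems}

\begin{itemize}
\item[$\diamond$] Our deterministic bounds differ by six levels of the tower. They say little about small $k$, and the exact ratio of the \textsc{cnn} problem remains unknown.

\item[$\diamond$] The lower bound uses widely separated weights and a very large number of scales on the line. What is the ratio of the weighted problem with a bounded number of distinct weights, or on hierarchically separated trees of bounded depth?

\item[$\diamond$] The generalized $k$-server problem is a sum of $k$ trivial systems in the sense of~\cite{KT04}. For which other metrical service systems does the sum have short ladders? By Theorem~\ref{th:criterion}, each such example is a new problem for which $\WFA_\lambda$ is competitive.
\end{itemize}

\end{document}
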